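# ALGEBRAIC CYCLES ON THE REAL MODELS OF A SMOOTH MANIFOLD

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed smooth manifold $M$, we determine all the subrings of $H^*(M,\mathbb Z/2)$ which occur as the ring of algebraic classes of a real algebraic model of $M$. They are the images of the cohomology of products of Real Wilson spaces which contain the Stiefel–Whitney classes and the classes of top degree. In particular, when $\dim M/2\le k<\dim M$, every subgroup of $H^k(M,\mathbb Z/2)$ containing the Stiefel–Whitney monomials is the group of algebraic classes of some model.

*Mathematics Subject Classification.* 14C25, 14P25, 14F42, 55N22.

## 1. Introduction

By the theorem of Nash and Tognoli, a closed smooth manifold $M$ of dimension $n\ge1$ has an *algebraic model*, that is, a connected smooth projective variety $X$ over $\mathbb R$ with a diffeomorphism $M\cong X(\mathbb R)$. The fundamental classes of the subvarieties of $X$ span a graded subring $H^*_{\rm alg}(X(\mathbb R))$ of $H^*(M,\mathbb Z/2)$, cf. [BoHa]. This subring depends on the model. The aim of this article is to find all the subrings obtained in this way.

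For a real K3 surface which is not maximal, Mangolte showed that every subgroup of $H^1$ becomes the group of classes of curves after a real deformation, and he gave a polarized version, cf. [Ma]. For general manifolds, Bochnak and Kucharz treated degree 1, and degree 2 under orientability and dimension hypotheses, cf. [BK1], [BK2]. Some classes are algebraic on no model, cf. [BD], [Te]. Kucharz obtained partial results in other degrees, under hypotheses on the subring, on the degree or on $M$, cf. [Ku1], [Ku2], [Ku3].

Let $M\mathbb R$ be Landweber's Real cobordism spectrum and $\rho$ the regular representation of $G={\rm Gal}(\mathbb C/\mathbb R)$. Put
$$W_k=(\Omega^\infty\Sigma^{k\rho}M\mathbb R)^G,$$
so that $[M,W_k]=M\mathbb R^{k\rho}(M)$. We prove that *a graded subring $A$ is the ring of algebraic classes of a model of $M$ if and only if it contains the classes $w_i(M)$ and $H^n(M,\mathbb Z/2)$ and is the image in cohomology of a map $M\to W_{k_1}\times\dots\times W_{k_r}$ with all $k_i\ge 1$*, Theorem 5.1.

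The main difficulty is to prevent classes above the middle degree from being algebraic, since the Lefschetz theorems give no control there.

*(1.1) Example.* Let $u$ be the generator of $H^1(\mathbb{RP}^7,\mathbb Z/2)$. A class which is algebraically equivalent to zero is orthogonal to all algebraic cycles, and this is a usual way to produce non-algebraic classes. Since $u^7\neq0$, the class $u$ is of this kind on no model. Nevertheless, by Theorem 5.1, some model of $\mathbb{RP}^7$ has no nonzero algebraic class in degrees $1,\dots,6$.

In a real family, a real cycle may turn into a non-real one, so we specialize complex cycles instead. We lift each class orthogonal to $A$ to an étale class, and we make the lift vanish on all complex subvarieties. Two results are used for this. Proposition 4.2 extends Kollár's divisibility argument [Ko] to all homology classes, torsion included. Theorem 4.3 combines vanishing properties of several representatives of one cobordism class in a single representative.

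Section 3 gives the necessary condition, a real counterpart of Totaro's cobordism obstruction [To], and constructs a variety on which $A$ is algebraic. The models are constructed in Section 5.

## 2. Topology of real varieties

Varieties are reduced, quasi-projective, possibly reducible, and defined over $\mathbb R$ unless otherwise stated. Coefficients are $\mathbb Z/2$ when omitted. We identify $H^*_{\text{ét}}(V)$ with the equivariant cohomology $H^*_G(V(\mathbb C))$.

If $G$ acts trivially on $N$, then $H^*_G(N)=H^*(N)[\omega]$. For $u\in H^j(N)$, put
$${\rm St}(u)=\sum_i {\rm Sq}^i(u)\,\omega^{j-i}\in H^{2j}_G(N).$$
This operation is additive and multiplicative. The equivariant Chern class of a line bundle restricts on the real points to ${\rm St}(w_1)$.

**(2.1) Definition.** *Let $V$ be projective and $j\ge1$. A class of degree $2j$ on $V(\mathbb C)$, equivariant or not, is inert if it evaluates to zero on every $j$-dimensional subvariety of $V_{\mathbb C}$.*

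Inert classes pull back to inert classes.

**(2.2) Lemma.** *Let $X$ be smooth projective and let $\xi\in H^{2j}_G(X(\mathbb C))$ be inert, with $\xi|_{X(\mathbb R)}={\rm St}(u)$. Then $u$ vanishes on the algebraic classes of $H_j(X(\mathbb R))$.*

*Proof.* Let $Z$ be a resolution of a $j$-dimensional subvariety. The equivariant Euler class of the normal bundle of $Z(\mathbb R)$ in $Z(\mathbb C)$ is $e=\sum w_i(Z(\mathbb R))\omega^{j-i}$. The localization formula gives
$$\int_{Z(\mathbb C)}\xi=\int_{Z(\mathbb R)}u\,\omega^j/e=\int_{Z(\mathbb R)}u.\qquad\square$$

**(2.3) Theorem.** *(Benoist) Let $C\subset\mathbb C^m$ be a Stein compact set and $\pi:I\to\mathbb A^m_{\mathbb C}$ a projective morphism. Then*
$$H^*_{\text{ét}}(I\times_{\mathbb A^m}{\rm Spec}\,\mathcal O(C))\cong H^*(\pi^{-1}(C)).$$

Cf. [Be]. If $I$ is real and $C$ is $G$-stable, the Hochschild–Serre spectral sequence gives the same statement for $\mathcal O(C)^G$ and $H^*_G$.

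**(2.4) Proposition.** *Let $Y$ be a projective variety and $B$ a finite complex containing $Y(\mathbb R)$ as a subcomplex. Let $\xi_a\in H^*_G(Y(\mathbb C))$ and $\xi_a^B\in H^*_G(B)$ be finitely many pairs of classes which agree on $Y(\mathbb R)$. Then there are a smooth projective variety $V\supset Y$, a map $B\to V(\mathbb R)$ extending the inclusion, and classes in $H^*_G(V(\mathbb C))$ inducing the $\xi_a$ and the $\xi_a^B$.*

*Proof.* We first construct a quasi-projective variety with these properties. Up to homotopy, $B$ is a compact semialgebraic set. Embed $Y$ in $\mathbb P^N$ so that $Y(\mathbb R)\subset\{y_0\ne0\}=\mathbb R^N$, and let $f_i$ be equations of $Y$, all of degree $d$. Let $\mathbb A$ be the affine space of triples $(a,b,c)$, where the $a_i$ are forms of degree $d$, the $b_1,\dots,b_N$ are linear forms, and $c$ is a vector of auxiliary coordinates. Put
$$I=\{f_i(y)=a_i(y),\ b_l(y)=0\}\subset\mathbb P^N\times\mathbb A.$$
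This is an affine bundle over $\mathbb P^N$, so it is smooth. The fibre of $\pi:I\to\mathbb A$ over $0$ is $Y$.

Choose a semialgebraic map $x:B\to\mathbb R^N$ extending the inclusion, and a semialgebraic map $c$ which embeds $B/Y(\mathbb R)$ and sends the base point to $0$. Map $B$ to $\mathbb A(\mathbb R)$ by
$$a_i=f_i(1,x)y_0^d,\qquad b_l=|c|\,(y_l-x_ly_0),\qquad c.$$
Let $C$ be the union of the image and of $0$. Over the image of a point of $B\setminus Y(\mathbb R)$, the fibre of $\pi$ is the single point $x$. Hence $\pi^{-1}(C)=Y(\mathbb C)\cup_{Y(\mathbb R)} B$. By Mayer–Vietoris and 2.3, our classes come from $I\times_{\mathbb A}{\rm Spec}\,\mathcal O(C)^G$.

The ring $\mathcal O(C)^G$ is noetherian by Frisch's theorem. It is regular over $\mathcal O(\mathbb A)$, since the completions at the points of $C$ agree. By Popescu's theorem it is a filtered colimit of smooth $\mathcal O(\mathbb A)$-algebras. So the classes are defined on $U=I\times_{\mathbb A}T$ for some smooth affine $T\to\mathbb A$ equipped with a continuous section $C\to T(\mathbb R)$. This gives $Y\subset U$ and $B\to U(\mathbb R)$.

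It remains to make $U$ projective. We treat each component separately and write $e=\dim U$. Choose a smooth compactification of $U$ with simple normal crossing boundary. Let $\mathcal U_m$ be the stack of $m$-th roots of the boundary components. Then
$$\varinjlim_m H^*_{\text{ét}}(\mathcal U_m)=H^*_{\text{ét}}(U).$$
Indeed, at a geometric point lying on $r$ branches of the boundary, the map on stalks of higher direct images is the isomorphism $\varinjlim H^*(\mu_m^r)\to H^*(\hat{\mathbb Z}^r)$. Fix $m$ such that the classes extend to $\mathcal U_m$.

We now slice, following [KrVi]. Let $L_i$ be the root line bundles, and let $P$ be the coarse space of $\mathbb P((\mathcal O\oplus\bigoplus L_i)^{2e+2})$. It is projective. A nontrivial stabilizer element does not act by a scalar on $\mathcal O\oplus\bigoplus L_i$, so the image $\Sigma\subset P$ of the stacky locus has codimension at least $2e+2$. The variety $P\setminus\Sigma$ is smooth and maps to $\mathcal U_m$. A summand $\mathcal O$ embeds $U$ in it.

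Take $\dim P-2e-1$ general real forms of large degree vanishing on $U$. Their differentials are independent along $U$, because the expected codimension of the degeneracy locus is $e+2$. Perturb them slightly into general real forms vanishing on $Y$, and let $V$ be their zero locus. It is smooth along $Y$ by compactness. It avoids $\Sigma$ and is smooth elsewhere by Bertini's theorem. Finally, the implicit function theorem moves the image of $B$ into $V(\mathbb R)$ by a small homotopy fixed on $Y(\mathbb R)$. $\square$

**(2.5) Theorem.** *(Akbulut–King, Benedetti–Tognoli) Let $N$ be a closed manifold containing a nonsingular real algebraic set $L$ as a submanifold with trivial normal bundle. Let $g$ be a null-bordant smooth map from $N$ to a nonsingular real algebraic set, regular on $L$. Then $N$ has a structure of nonsingular real algebraic set in which $L$, with its given structure, is an algebraic subset, and for which $g$ is homotopic to a regular map equal to $g$ on $L$.*

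Cf. [AK], §2.8, and [BT].

## 3. Algebraic cycles and Wilson spaces

Let $\Omega^*$ be algebraic cobordism and $\mathbb L$ the Lazard ring, cf. [LeMo]. For smooth $X$ one has $\Omega^k(X)=[X,\mathcal W_k]$, where $\mathcal W_k=\Omega^\infty\Sigma^{2k,k}{\rm MGL}$, cf. [Le].

The functor $X\mapsto X(\mathbb R)$ extends to a functor $r$ on motivic spaces which preserves colimits and finite products. Put $F_k=r\mathcal W_k$. A class $x\in\Omega^k(X)$ defines a map $x_{\mathbb R}:X(\mathbb R)\to F_k$.

The equivariant realization of ${\rm MGL}$ is $M\mathbb R$, cf. [HeOr]. This gives infinite loop maps $F_k\to W_k$, compatible with products. Passing to geometric fixed points gives $M\mathbb R^{k\rho}(M)\to MO^k(M)\to H^k(M)$, hence a class $\iota_k\in H^k(W_k)$. The class $x_{\mathbb R}^*\iota_k$ is the Borel–Haefliger class of the cycle underlying $x$.

Sum and product make $H_*(F_\bullet)$ and $H_*(W_\bullet)$ into Hopf rings over $\mathbb L$. The orientation gives maps $\mathbb{RP}^\infty\to F_1\to W_1$.

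**(3.1) Theorem.** *(Kitchloo–Wilson, Hill–Hopkins) The Hopf ring $H_*(W_\bullet)$ is the mod 2 Ravenel–Wilson Hopf ring with degrees halved. That is, it is freely generated over $\mathbb L$ by $H_*(\mathbb{RP}^\infty)$, subject to the relations saying that the orientation is pointed and satisfies the formal group law.*

Cf. [KiWi], Theorem 1.5, and [HiHo]. In particular, for $k\geq 1$, the space $W_k$ is connected and $1,\iota_k$ is a basis of $H^{\le k}(W_k)$.

**(3.2) Theorem.** *(Elmanto–Hoyois–Khan–Sosnilo–Yakerson) For $k\ge1$, the space $\mathcal W_k$ is motivically equivalent to the moduli stack $\mathcal F_k$ of finite quasi-smooth derived schemes of virtual relative dimension $-k$.*

Cf. [EHKSY], §1.3.

In the rest of this section, $W,F,\mathcal W,\mathcal F$ denote the products of the corresponding objects over a finite list of indices $k_i\ge1$.

**(3.3) Proposition.** *For every map $f:M\to W$, there are a smooth projective variety $V$ and a map $g:M\to V(\mathbb R)$ such that*

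1. $g^*H^*(V(\mathbb R))=g^*H^*_{\rm alg}(V(\mathbb R))=f^*H^*(W)$;
2. *every class in $g_*H_*(M)$ is algebraic.*

The proof uses three lemmas. The first adapts Vishik's induction for unstable operations [Vi]. Let $\mathcal R_\bullet\subset H_*(F_\bullet)$ be the sub-Hopf ring generated by $\mathbb L$ and $H_*(\mathbb{RP}^\infty)$.

**(3.4) Lemma.** *Let $X$ be smooth, $k\in\mathbb Z$ and $x\in\Omega^k(X)$. Then*
$$x_{\mathbb R}^*H^*(F_k)\subset H^*_{\rm alg}(X(\mathbb R))\quad\text{and}\quad x_{\mathbb R*}H_*(X(\mathbb R))\subset\mathcal R_k.$$

*Proof.* We argue by induction on $\dim X$, with $X$ connected. Both assertions hold for constants. By the Künneth formula they are stable under sums of classes $x$. They may be checked after a projective birational morphism $p$ with smooth source, since $p_*p^*=1$ on $H^*(X(\mathbb R))$.

The class $x$ is equal to a constant of $\mathbb L$ on a dense open set [LeMo]. After blowing up, the complement of this open set is a simple normal crossing divisor. The localization sequence then reduces us to $x=i_*y$, where $i:D\to X$ is a smooth divisor with normal bundle $N$.

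In this case $x$ factors as $X\to{\rm Th}(N)\to\mathbb P^\infty\wedge\mathcal W_{k-1}\to\mathcal W_k$. So $x_{\mathbb R}$ factors as
$$X(\mathbb R)\to{\rm Th}(N(\mathbb R))\to\mathbb{RP}^\infty\wedge F_{k-1}\to F_k.$$
Its image in homology lies in the Hopf ring product of $H_*(\mathbb{RP}^\infty)$ and $y_{\mathbb R*}H_*(D(\mathbb R))$. Its image in cohomology consists of sums of classes $i_*(w_1(N)^a\,y_{\mathbb R}^*b)$. The induction hypothesis for $y$ gives both assertions. $\square$

**(3.5) Lemma.** *The motivic space $\mathcal W$ is a filtered colimit of motivic spaces $\mathcal K$ such that each map $\mathcal K\to\mathcal W$ factors through a smooth variety.*

*Proof.* We use two properties of $\mathcal F$, compare [EHKSY], Appendix A.

(a) *If $R=R_0\times_{R_{01}}R_1$ with $R_1\to R_{01}$ surjective, then $\mathcal F(R)=\mathcal F(R_0)\times_{\mathcal F(R_{01})}\mathcal F(R_1)$.*

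Connective modules glue along such a square, cf. [Lu], 16.2.0.2. Hence so do derived algebras and, being the dualizable objects, perfect modules. The glued algebra is therefore perfect over $R$, and has a perfect cotangent complex. The rank and the Tor-amplitude of this complex can be read at residue fields, so they can be read on the two pieces.

(b) *Every element of $\mathcal F(R)$ comes from a smooth $\mathbb R$-algebra.*

Embed the finite derived scheme $Z$ in $\mathbb A^N_R$. Its normal bundle extends to a vector bundle on an affine étale neighbourhood of $Z$. After shrinking this neighbourhood, $Z$ is the derived zero locus of a section. These data are defined over a finitely generated subalgebra $P/J$ of $R$, with $P$ a polynomial ring. After refining the neighbourhood they lift to $P$, cf. [St], Tags 04D1 and 07M5. The lifted zero locus is finite over $P/J$. By Zariski's main theorem, over the henselization of $P$ along $J$ it splits into a finite part and a part whose fibre over $P/J$ is empty. The finite part is defined over an étale $P$-algebra mapping to $P/J$. This proves (b).

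Now work with presheaves of spaces on smooth affine varieties. Apply the small object argument to the maps $T\times\partial\Delta^m\to T\times\Delta^m$, where $T$ is smooth affine and $\Delta^m$ is the algebraic simplex. We obtain a cell complex $\mathcal K_\infty\to\mathcal F$ with the lifting property for these maps. It is an $\mathbb A^1$-equivalence, cf. [Lu], A.5.3.1. The complex $\mathcal K_\infty$ is a filtered colimit of finite cell complexes $\mathcal K$.

Suppose that $\mathcal K\to\mathcal F$ factors through a smooth affine $U$, and attach one more cell. The attaching map gives a morphism of schemes $T\times\partial\Delta^m\to U$. By (a), the map to $\mathcal F$ factors through the affine scheme $U\sqcup_{T\times\partial\Delta^m}(T\times\Delta^m)$. By (b), it factors through a smooth affine variety. We conclude by induction on the number of cells and 3.2. $\square$

By 3.5, every homology class of $F_k$ comes from a smooth variety when $k\ge1$. So 3.4 gives
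$$H_*(F_k)=\mathcal R_k\qquad(k\ge1).\tag{3.6}$$

**(3.7) Lemma.** *The map $F\to W$ is an isomorphism in mod 2 homology. Every map $M\to W$ induces the same map in cohomology as some map which lifts to $F$.*

*Proof.* It suffices to treat one factor. The relations in 3.1 hold for the orientation of ${\rm MGL}$, hence in $H_*(F_\bullet)$. So $H_*(F_k)\to H_*(W_k)$ has a section with image $\mathcal R_k$. By 3.6 it is bijective.

The relative homotopy groups of the infinite loop map $F_k\to W_k$ are therefore $\mathbb Z[1/2]$-modules. Hence the cokernel $Q$ of $[M,F_k]\to[M,W_k]$ has no 2-torsion. It is finitely generated, as are the homotopy groups of $W_k$.

Since $MO$ is rationally trivial, $\pi_i(W_k)\otimes\mathbb Q$ is the $G$-invariant part of $\widetilde{MU}{}^{2k}(S^i)\otimes\mathbb Q$. It vanishes unless $i=4l$. In that case it is spanned by the classes $a\,c_{2l}(E\otimes\mathbb C)$, where $a\in\mathbb L$ and $E$ generates $\widetilde{KO}(S^{4l})$. These classes lift to $F_k$ through a Grassmannian. Thus $Q\otimes\mathbb Q=0$, and $Q$ has finite odd order.

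Choose $s$ with $2^s>n$, and a multiple $N$ of $|Q|$ with $N\equiv1\bmod 2^s$. For every $f\in[M,W_k]$, the element $Nf$ lifts. On the Hopf algebra $H^*(W_k)$, multiplication by $2^s$ factors through the $s$-th power of Frobenius, so it vanishes in degrees $1,\dots,n$. Hence $(Nf)^*=f^*$. $\square$

*Proof of Proposition 3.3.* By 3.7 we may assume that $f$ takes its values in $F$. By 3.6, $H_*(F)$ is spanned by the classes $[N(\mathbb R)]$, for motivic maps $N\to\mathcal W$ from products of projective spaces. Since $M$ and the varieties $N$ are compact objects, we can choose $\mathcal K$ in 3.5 such that:

- $f$ lifts to $f':M\to r\mathcal K$;
- $\ker f'_*=\ker f_*$;
- the image of $f'_*$ lies in the span of the classes $[N(\mathbb R)]$, for motivic maps $N\to\mathcal K$.

Factor $\mathcal K\to U\to\mathcal W$ with $U$ smooth. Let $V$ be a smooth compactification of $U$, and let $g$ be the composite $M\to r\mathcal K\to V(\mathbb R)$.

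Cobordism classes extend from $U$ to $V$, so 3.4 gives $f^*H^*(F)\subset g^*H^*_{\rm alg}(V(\mathbb R))$. The inclusion $\ker f_*\subset\ker g_*$ gives $g^*H^*(V(\mathbb R))\subset f^*H^*(F)$. This proves (1).

Let $h:N\to V$ be a motivic map. Pull back the cobordism class of the diagonal by $h\times{\rm id}_V$ and push it forward to $V$. The real cycle class is represented by the classes $\iota_k$, so it is natural for motivic maps. The real class of the resulting cycle is therefore $h_*[N(\mathbb R)]$. This proves (2). $\square$

## 4. Algebraic cycles on very general subvarieties

A point is *very general* if it lies outside a countable union of proper closed complex subvarieties. In a real affine space, the very general real points are dense.

**(4.1) Lemma.** *Let $V$ be a complex projective variety, $S$ an irreducible variety, and $\mathcal Z\subset V\times S$ a closed subset. Let $s\in S$ be very general and $s_0\in S$ arbitrary. Then every subvariety of $\mathcal Z_s$ is homologous in $V$ to an algebraic cycle supported on $\mathcal Z_{s_0}$.*

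*Proof.* The pairs consisting of a point $s$ and an effective cycle supported on $\mathcal Z_s$ form a countable union of irreducible varieties proper over $S$. Take $s$ outside the images of those which do not map onto $S$. $\square$

**(4.2) Proposition.** *Let $V$ be a smooth complex projective variety, $L$ an ample line bundle and $q\ge1$. There is an integer $k\geq 1$ with the following property. If $l\ge1$ and $H\in|lkL|$ is very general, then every subvariety of $H$ of positive dimension has zero class in $H_*(V,\mathbb Z/q)$.*

*Proof.* We may assume that $V$ is connected, of dimension $d$. By [Bh], some finite surjective morphism $V_1\to V$ kills $H^{>0}(V,\mathbb Z/q)$. We take $V_1$ normal and Galois over $V$, with group $\Gamma$.

Let $\tau\in\Gamma$. At every point not fixed by $\tau$, some rational function $f$ with $\tau f=\zeta f$ and $\zeta\ne1$ is regular and invertible. To see this, decompose the functions on an invariant affine neighbourhood into eigenfunctions. Finitely many pairs $(\tau,f)$ suffice for all $\tau$ and all points. Let $\pi:V_2\to V$ be the normalization of $V$ in the field obtained from $\mathbb C(V_1)$ by adjoining a root of order $d!\,|\Gamma|$ of each $f$.

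Let $Z_2\subset V_2$ be an irreducible subvariety with images $Z_1\subset V_1$ and $Z\subset V$. We claim that *if $Z_2\to Z$ has degree at most $d$, then $Z_1\to Z$ is birational.*

Otherwise some $\tau$ preserves $Z_1$ and acts nontrivially on it. One of the corresponding functions $f$ is invertible at the generic point of $Z_1$. Its restriction is a power of order $d!\,|\Gamma|$ in $\mathbb C(Z_2)$. Taking the norm to $\mathbb C(Z_1)$, an extension of degree at most $d$, we find that $f=z^{|\Gamma|}$ with $z\in\mathbb C(Z_1)$. Then $\tau z/z$ is a constant, and
$$\zeta=(\tau z/z)^{|\Gamma|}=\tau^{|\Gamma|}z/z=1.$$
This contradiction proves the claim.

For $l$ large, any $d+1$ distinct points impose independent conditions on $|l\pi^*L|$. The $(d+1)$-tuples contained in a fibre of $\pi$ form a variety of dimension at most $d$. So a general $H_2\in|l\pi^*L|$ meets each fibre in at most $d$ points.

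By the claim, every irreducible subvariety of $\pi(H_2)$ is the birational image of a subvariety of $V_1$. If its dimension is positive, its class modulo $q$ is therefore zero. Since $\pi_*H_2\in|l\deg(\pi)L|$, Lemma 4.1 concludes. $\square$

**(4.3) Theorem.** *Let $V$ be smooth projective, let $R_0,\dots,R_p\subset V$ be smooth closed subvarieties, and let $q\geq 1$. Suppose that $\gamma\in\Omega_m(V)$ lies in the image of each $\Omega_m(R_i)$. Then*
$$\gamma=\sum\pm[Y_l\to V],$$
*where the $Y_l$ are smooth projective and have the following property: every class in $H^{2j}(V(\mathbb C),\mathbb Z/q)$, $j\ge1$, which vanishes on at least one $R_i(\mathbb C)$ is inert on all the $Y_l$.*

We shall put representatives of $\gamma$ in one irreducible family by means of quadrics, as in the theory of Euler class groups, cf. [AF].

Let $E$ be a vector bundle of rank $c$ on a smooth variety $U$. Put $\pi(U,E)=[\mathbf 1,{\rm Th}(E)]_{SH(U)}$, and consider the bundle
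$$Q(E)=\{(s,\varphi,z)\in E\oplus E^\vee\oplus\mathcal O:\ \varphi(s)=z(1-z)\}.$$
The locus $\{s=0,\ z=0\}$ is a vector bundle over $U$, with normal bundle $E$. Its complement is $\mathbb A^1$-contractible over $U$, cf. [ADF]. Hence $Q(E)\simeq{\rm Th}(E)$.

A section $v$ of $Q(E)$ thus has a class in $\pi(U,E)$, which vanishes outside $Z(v)=v^{-1}\{s=0,\ z=0\}$. We call $v$ *transversal* if $s$ vanishes transversally along $Z(v)$. In that case $Z(v)$ is *$E$-framed*, that is, smooth with normal bundle identified with $E$, and the class of $v$ is the Gysin image of $1$.

**(4.4) Lemma.** *Suppose that $U$ is affine, that $c\geq 3$ and that $\dim U\le2c-2$.*

1. *Every element of $\pi(U,E)$ is the class of a transversal section.*
2. *Every $E$-framed closed subvariety is $Z(v)$, with its framing, for some transversal $v$.*
3. *Sections $v_0,\dots,v_p$ with the same class belong to one algebraic family of sections parametrized by $\mathbb A^p$.*

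*Proof.* The bundle $Q(E)$ is the unit sphere of the form $4\varphi(s)+w^2$, where $w=1-2z$. It is homogeneous under the special orthogonal group scheme $\mathcal G$ of this form, and is locally the quotient ${\rm SO}_{2c+1}/{\rm SO}_{2c}$ of split groups. Nisnevich torsors under these two groups are $\mathbb A^1$-invariant on smooth affine varieties, cf. [AHW], §3.3. By [AHW], Theorem 2.4.2, applied over $U$, the motivic homotopy classes of sections are the actual sections modulo chains of $\mathbb A^1$-homotopies.

By [ABH], Theorem 1, the fibre of $S^{2c,c}\to\Omega^\infty\Sigma^\infty S^{2c,c}$ is $(2c-2)$-connected. Locally on $U$, this is the map from the Nisnevich sheaf of unstable sections of ${\rm Th}(E)$ to that of stable sections. As $\dim U\le2c-2$, it is bijective on components of global sections. So $\pi(U,E)$ is the set of sections of $Q(E)$ modulo chains of homotopies.

(1) Let $a$ and $b$ range over finite-dimensional spaces of sections generating $E$ and $\Lambda^2E$. Deform $v$ by
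$$s'=s+(1-2z-\varphi(a))a+\varphi\lrcorner b,\qquad\varphi'=\varphi,\qquad z'=z+\varphi(a).$$
At a point where $s'=0$ and $z'=0$, the derivative of $s'$ in $(a,b)$ is surjective. Indeed, if $\varphi=0$ it is $\delta a$. Otherwise the $\varphi\lrcorner\delta b$ span $\ker\varphi$, and $\varphi(\delta s')=\varphi(\delta a)$. By generic smoothness, a general $(a,b)$ gives a transversal section.

(2) Let $J$ be the ideal of the subvariety. Lift $E^\vee\to J/J^2$ to $s:E^\vee\to J$. Nakayama's lemma gives $z\in J$ with $(1-z)J\subset{\rm im}(s)$. Choose $\varphi$ with $\varphi(s)=z(1-z)$.

(3) Let $v(t)$ be a homotopy. The elements of $\mathcal G$ carrying $v(0)$ to $v(t)$ form a Nisnevich torsor on $U\times\mathbb A^1$ under the stabilizer of $v(0)$. It is trivial at $t=0$, hence trivial. So $v(t)=g(t)v(0)$ with $g(0)=1$. Multiplying along a chain, we obtain $v_i=g_i(1)v_0$ with $g_i(0)=1$. The required family is $g_1(t_1)\cdots g_p(t_p)v_0$. $\square$

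*Proof of Theorem 4.3.* Let $S$ be the tautological bundle on ${\rm Gr}={\rm Gr}(N,2N)$. By [Le] and the definition of ${\rm MGL}$,
$$\Omega_m(V)=\varinjlim_N\ \pi_{2m,m}\big(V_+\wedge{\rm Th}(S-\mathcal O^N)\big),$$
and likewise for the $R_i$. For $N$ large, $\gamma$ therefore has a lift at stage $N$ which comes from each $R_i$.

Let $J$ be an abelian variety of large dimension $g$. Put
$$P=V\times{\rm Gr}\times J,\qquad E=T_{V\times{\rm Gr}}\oplus S\oplus\mathcal O^{g-N-m},$$
and define $P_i\subset P$ and $E_i$ in the same way from $R_i$. Since $T_J$ is trivial, Atiyah duality identifies $\pi(P,E)$ with $\pi_{2m,m}{\rm Th}_P(S-\mathcal O^N)$. Using the origin of $J$, our lift gives $\tilde\gamma\in\pi(P,E)$. It is a Gysin image from each $\pi(P_i,E_i)$, and its image in $\Omega_m(P)$ pushes forward to $\gamma$.

Choose a real ample hypersurface $H\subset P$ as in 4.2, and put $U=P\setminus H$. The ranks of $E$ and $E_i$ are $\dim P-m$ and $\dim P_i-m$. As $g$ is large, Lemma 4.4 applies on $U$ and on $U\cap P_i$.

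By 4.4(1), the class on $U\cap P_i$ is represented by an $E_i$-framed subvariety $X_i$. The quotient $E/E_i$ is the normal bundle of $P_i$, and exact sequences of bundles split on the affine variety $X_i$. So $X_i$ is $E$-framed in $U$. By transitivity of Gysin maps, it represents $\tilde\gamma|_U$. By 4.4(2) and (3), all the $X_i$ occur among the $Z(v_t)$, for a family $v_t$ with $t\in\mathbb A^p$.

Let $t$ be a very general real point and $Z=Z(v_t)\cup H$. The class $\tilde\gamma$ vanishes on $P\setminus Z$. By the localization sequence, $\gamma$ comes from $\Omega_m(Z)$, so it is a combination of smooth projective varieties $Y_l\to Z$.

Apply 4.1 to the family $Z(v_t)\cup H$. For every $i$, each subvariety of $Z_{\mathbb C}$ is homologous in $P$ to a cycle on $X_i\cup H$. In positive dimension, the components lying in $H$ are zero modulo $q$. The other components map to $R_i$. This gives the required property. $\square$

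Fix finitely many integers $j_a\ge1$ and put $K=\prod K(\mathbb Z/2,j_a)$. Its unoriented bordism $\mathfrak N_*(K)$ is a ring for the Pontryagin product.

Let $Y'$ be a product of projective spaces. For each $a$, let $\mu'_a$ be a sum of monomials of degree $j_a$ in the hyperplane classes. These define $u':Y'(\mathbb R)\to K$. We call
$$\beta'=[Y'(\mathbb R),u']+[Y'(\mathbb R),0]\in\mathfrak N_*(K)$$
an *elementary class*.

**(4.5) Proposition.** *Let $\beta'$ and $\beta''$ be elementary classes. There are a smooth projective variety $Y$ and inert classes $\xi_a\in H^{2j_a}_G(Y(\mathbb C))$ such that $(Y(\mathbb R),\xi)$ is bordant to ${\rm St}(\beta'\beta'')$, as a manifold equipped with classes in $H_G^{2j_a}$.*

*Proof.* We first represent $\beta'$ by a torsion class. Let $\phi:Y'\to Y'$ be the map which squares all coordinates, and let $L=\mathcal O(1,\dots,1)$. Consider the sections
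$$t_0t_1H^0(L^2),\qquad t_0^2\,\phi^*H^0(L),\qquad t_1^2\,\phi^*H^0(L)$$
on $Y'\times\mathbb P^1$. Together with the projection to $\mathbb P^1$, they map $Y'\times\mathbb P^1$ onto a projective variety $V_0'$. Topologically, $V_0'$ is obtained by attaching the fibres over $0$ and $\infty$, by means of $\phi$, to two copies $Y'_+$ and $Y'_-$ of $Y'$.

The map $\phi$ kills the equivariant hyperplane classes $h_i$ modulo 2. By Mayer–Vietoris, there are classes $\eta'_i\in H^2_G(V'_0(\mathbb C))$ equal to $h_i$ on $Y'_+$ and to $0$ on $Y'_-$. By 2.4, they extend to a smooth projective variety $V'\supset V'_0$.

Put $\gamma'=[Y'_+]-[Y'_-]\in\Omega_*(V')$. The two pushforwards $\Omega_*(Y')\to\Omega_*(V')$ agree on the image of $\phi_*$, because of the cobordism $Y'\times\mathbb P^1$. In the basis of products of linear subspaces, $\phi_*$ is triangular with powers of 2 on the diagonal. Hence $2^s\gamma'=0$ for some $s$.

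Construct $V''$, $\eta''$ and $\gamma''$ in the same way, with the same $s$. On $V=V'\times V''\times Y'\times Y''$, put
$$\gamma=\gamma'\times\gamma''\times{\rm pt}\times{\rm pt},\qquad \xi_a=\mu'_a(\eta')+\mu''_a(\eta'').$$
Taking real points defines a homomorphism $\Omega_*(V)\to\mathfrak N_*(V(\mathbb R))$. The image of $\gamma$, equipped with $\xi$, is ${\rm St}(\beta'\beta'')$.

The class $\gamma$ comes from
$$R_0=(Y'_+\sqcup Y'_-)\times(Y''_+\sqcup Y''_-)\times{\rm pt}\times{\rm pt}.$$
Define $R_1$ by replacing $Y'_+\times{\rm pt}\subset V'\times Y'$ with the graph of $\phi^k$. Define $R_2$ symmetrically, using $Y''_+$.

We check that $\gamma$ also comes from $R_1$ and $R_2$ when $k$ is large. In $\Omega^*(Y'\times Y')={\rm End}_{\mathbb L}\,\Omega^*(Y')$, the graph of $\phi^k$ acts by $h_i\mapsto[2^k](h_i)$, and the graph of a constant map acts by $h_i\mapsto0$. The $h_i$ are nilpotent, so for $k$ large the two graphs are congruent modulo $2^s$. Since $2^s\gamma''=0$, the replacement does not change $\gamma$. The same argument applies to $R_2$.

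Apply 4.3 with $q=2^{kJ+1}$, where $J=\max j_a$, and let $Y=\bigsqcup Y_l$. Let $\delta'_i$ be the integral hyperplane classes of the factor $Y'$ of $V$. Let $\epsilon:\mathbb Z/2\to\mathbb Z/q$ be the injection. With coefficients $\mathbb Z/q$, the class
$$\theta_a=2^{k(J-j_a)}\mu'_a(\delta')$$
vanishes on $R_0$. The class $\theta_a-\epsilon(\mu'_a(\eta'))$ vanishes on $R_1$: on the graph we have $\delta'_i=2^kh_i$ and $\eta'_i=h_i$, and over $Y'_-$ both terms are zero.

Both classes are therefore inert on $Y$, and so is $\mu'_a(\eta')$. Using $R_2$, the same holds for $\mu''_a(\eta'')$. Hence $\xi_a$ is inert on $Y$. $\square$

## 5. Algebraic cycles on algebraic models

Let $M$ be a nonempty closed smooth manifold of dimension $n\ge1$, not necessarily connected.

**(5.1) Theorem.** *Let $A\subset H^*(M,\mathbb Z/2)$ be a graded subring. There is an algebraic model $X$ of $M$ with $H^*_{\rm alg}(X(\mathbb R))=A$ if and only if*

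1. *$A$ contains $H^n(M,\mathbb Z/2)$ and the Stiefel–Whitney classes of $M$;*
2. *$A=f^*H^*(W_{k_1}\times\dots\times W_{k_r},\mathbb Z/2)$ for some integers $k_i\ge1$ and some continuous map $f$.*

**(5.2) Corollary.** *Let $0<k<n$. A subgroup of $H^k(M,\mathbb Z/2)$ is equal to $H^k_{\rm alg}(X(\mathbb R))$ for some model $X$ if and only if it contains the Stiefel–Whitney monomials of degree $k$ and lies in the image of $M\mathbb R^{k\rho}(M)$. The second condition is automatic if $2k\ge n$.*

In particular, for $n\geq 2$, the classes of real algebraic curves can be made to fill exactly any subgroup of $H_1(M,\mathbb Z/2)$ which contains the duals of the Stiefel–Whitney monomials.

**(5.3) Corollary.** *Take any family of real vector bundles on $M$ which includes $TM$. The subring generated by their Stiefel–Whitney classes and by $H^n(M,\mathbb Z/2)$ is the ring of algebraic classes of a model of $M$.*

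*Proof of Theorem 5.1.* Let $X$ be a model. Condition (1) holds because points and Chern classes are algebraic. Choose classes $x_i\in\Omega^{k_i}(X)$ whose real classes span $H^{>0}_{\rm alg}(X(\mathbb R))$, and let $f$ be the associated map to $\prod W_{k_i}$. The image of $f^*$ contains these classes, and it is algebraic by 3.4. This gives (2).

Conversely, suppose that $A$ satisfies (1) and (2). Let $g:M\to V_A(\mathbb R)$ be given by 3.3. For $1\le j\le n$, choose a basis of the orthogonal of $A^{n-j}$ in $H^j(M)$. Denote all these classes by $u_a$ and their degrees by $j_a$. They define $u:M\to K=\prod K(\mathbb Z/2,j_a)$.

**(5.4) Lemma.** *There are a smooth projective variety $Y$ of dimension $n$, a morphism $Y\to V_A$ and inert classes $\xi_a\in H^{2j_a}_G(Y(\mathbb C))$ such that $(Y(\mathbb R),\xi)$ and $(M,{\rm St}(u))$ are bordant over $V_A(\mathbb R)$.*

This lemma is proved below. Let $B$ be such a bordism. By 2.4, the $\xi_a$ extend to a smooth projective variety $V\supset Y$, compatibly with a map $B\to V(\mathbb R)$. We obtain a map $B\to(V_A\times V)(\mathbb R)$ which is regular on $Y(\mathbb R)$.

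We now follow Tognoli's construction. Extend this map to the double $\tilde B$ of $B$ by folding, and smooth it relative to $Y(\mathbb R)$. The result is null-bordant. By 2.5 and resolution of singularities, there are a smooth projective variety $S$ with $S(\mathbb R)=\tilde B$ and a morphism $\psi:S\to V_A\times V$ whose real part is homotopic to our map. Moreover, the Zariski closure $D$ of $Y(\mathbb R)$ is a divisor with $D(\mathbb R)=Y(\mathbb R)$ and $\psi(D)\subset V_A\times Y$. So the classes $\psi^*\xi_a$ are inert on $D$.

The hypersurfaces $M$ and $Y(\mathbb R)$ are homologous in $\tilde B$. Hence the real line bundle defined by $\mathcal O(D)$ has a smooth section $\sigma$ which vanishes transversally, exactly along $M$.

Let $L$ be an ample line bundle on $S$ with a section $\lambda$ having no real zero. Let $k$ be given by 4.2 for $q=2$. By the Stone–Weierstrass theorem, for $l$ large, $\sigma$ is $C^1$-approximated by quotients $s/\lambda^{lk}$, where $s$ is a section of the very ample bundle $\mathcal O(D)\otimes L^{lk}$. Choose such an $s$ which is real and very general, and let $X$ be its zero locus. Then $X$ is smooth, and $X(\mathbb R)$ is isotopic to $M$ in $\tilde B$.

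The linear system of $X$ contains $D+H$, with $H$ as in 4.2. By 4.1, the classes $\psi^*\xi_a$ are inert on $X$. They restrict to ${\rm St}(u_a)$ on $X(\mathbb R)$. By 2.2, each $u_a$ is orthogonal to the algebraic classes, so
$$H^i_{\rm alg}(X(\mathbb R))\subset A^i\qquad(0\le i<n).$$
The same inclusion holds for $i=n$ by (1). The morphism $X\to V_A$ and 3.3(1) give the reverse inclusion in all degrees.

Finally, $A^0=\mathbb Z/2$, so only one component of $X$ has real points. This component is the required model. $\square$

*Proof of Lemma 5.4.* Let $I=H_{>0}(K)$, an ideal for the Pontryagin product. The annihilator of $H_0(K)+I^2$ in $H^*(K)$ is the space of primitive classes. This space is spanned by the Steenrod operations on the fundamental classes, and for $K(\mathbb Z/2,j)$ it is detected by the class $x_1\cdots x_j$ on $(\mathbb{RP}^\infty)^j$, cf. [Se].

Dually, the images of the groups $H_*((\mathbb{RP}^\infty)^{j_a})$ generate the algebra $H_*(K)$. So $I$ is spanned by homology classes of elementary classes, and $I^2$ by those of products $\beta'\beta''$.

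Put
$$\mathcal H=H^{\rm alg}_*(V_A(\mathbb R))\otimes(H_0(K)+I^2).$$
Choose a homogeneous basis $(e_l)$ of $H_*(V_A(\mathbb R)\times K)$ extending a basis of $\mathcal H$, and lift each $e_l$ to a bordism class $z_l$. We can arrange that, for $e_l\in\mathcal H$,
$$z_l=[N(\mathbb R)]\times1\qquad\text{or}\qquad z_l=[N(\mathbb R)]\times\beta'\beta'',$$
where $N\to V_A$ is a morphism from a smooth projective variety. The $z_l$ form a basis over $\mathfrak N_*$, so we can write $[M,(g,u)]=\sum c_lz_l$.

The annihilator $\mathcal H^\perp$ is spanned by the classes $b=\alpha\otimes\theta$ such that either $\alpha$ kills algebraic homology or $\theta$ is primitive. For such a class $b$ and a Stiefel–Whitney monomial $w$, consider the characteristic number $\int w\,b$.

*This number vanishes on $M$.* If $\alpha$ kills algebraic homology, then $g^*\alpha=0$ by 3.3(2). If $\theta$ is primitive, note that $w\,g^*\alpha\in A$ by 3.3(1). The ring $A$ is stable under Steenrod squares and contains the Wu classes. By Wu's formula, the number is therefore a sum of terms $\int u_a\,a'$ with $a'\in A$, and these are zero.

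*It vanishes on $c_lz_l$ when $e_l\in\mathcal H$.* In the first case, this holds because the Stiefel–Whitney classes of $N(\mathbb R)$ are algebraic. In the second case, it holds because $\theta(0)=0$ and $\theta(u'+u'')+\theta(u')+\theta(u'')=0$.

These numbers thus vanish on $\sum_{e_l\notin\mathcal H}c_lz_l$. Suppose that this sum has a nonzero term, and choose one for which $e_l$ has maximal degree. Taking for $b$ the dual basis vector of $e_l$, we obtain all the Stiefel–Whitney numbers of $c_l$. So $c_l=0$, a contradiction.

Hence only the terms with $e_l\in\mathcal H$ occur. Represent each $c_l$ by the real points of a smooth projective variety, and each ${\rm St}(\beta'\beta'')$ by means of 4.5. The disjoint union $Y$ of the resulting products has the required properties. $\square$

*Proof of Corollaries 5.2 and 5.3.* Let $E$ be a real vector bundle on $M$. The Real Chern class $c_i(E\otimes\mathbb C):M\to W_i$ factors through $BO$ and pulls $\iota_i$ back to $w_i(E)$. The images of these maps in cohomology therefore generate exactly the Stiefel–Whitney ring of $E$. Similarly, every class of $H^n(M)$ is obtained from a map $M\to S^n\to W_n$. As $H^*(M)$ is finite, finitely many such maps suffice, and 5.3 follows from 5.1.

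The conditions of 5.2 are necessary, since $\Omega^k(X)\to H^k_{\rm alg}(X(\mathbb R))$ is surjective and factors through $M\mathbb R^{k\rho}(M)$. Conversely, take the maps just described for $TM$ and $H^n(M)$, together with lifts $M\to W_k$ of a basis of the subgroup. Since $H^{\le k}(W_k)$ is spanned by $1$ and $\iota_k$, the resulting ring has the prescribed subgroup in degree $k$. Theorem 5.1 then gives the model.

Finally, if $2k\ge n$, every class of degree $k$ lifts to the Thom space $MO(k)$, cf. [Th]. This space is the fixed locus of the Real Thom space $MU(k)$, so it maps to $W_k$. $\square$
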